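\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hex}{h_{\mathrm{ex}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\title[Regularity of stable limiting GL vorticities]{Regularity of mean-field limiting vorticities for stable solutions of the Ginzburg-Landau equations in 2D}
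\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stable solutions of the two-dimensional Ginzburg-Landau (GL) equations as the inverse $\e$ of the GL parameter tends to zero. For all applied fields $1\ll\hex\ll\e^{-1/2}$, under the energy bound natural for $O(\hex)$ vortices, we prove that the limiting vorticity is the bounded function $h\one_{\{\nabla h=0\}}$, where $h$ is the limiting magnetic field. Thus stability prevents the vorticity from concentrating on curves, which answers a question of Sandier and Serfaty. A bound on the Morse index is enough, and convergence of the energies is not assumed. We also remove this assumption from Rodiac's formula for the limit of the second inner variation. Without magnetic field, we show that the limiting vorticity of stable solutions vanishes. The proof combines inner variations with a correction of the vector potential, and tests the resulting inequality on transverse plane waves.
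\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ginzburg-Landau equations in the London limit}

A type-II superconductor occupying a smooth, bounded, simply connected domain $\Om\subset\R^2$, in an applied field $\hex=\hex(\e)>0$, is modelled by the energy
\[
\GL_\e(u,A)=\frac12\int_\Om\Big(|\nabla_Au|^2+\frac{(1-|u|^2)^2}{2\e^2}+|\curl A-\hex|^2\Big).
\]
Here $u:\Om\to\mathbb C$, $A:\Om\to\R^2$ and $\nabla_A=\nabla-iA$. The induced field, the current and the vorticity are
\[
h=\curl A,\qquad j=\langle iu,\nabla_Au\rangle,\qquad \mu=\curl(j+A).
\]
Critical points solve
\begin{equation}\label{eq:GL}
\left\{\begin{aligned}
-(\nabla_A)^2u&=\e^{-2}(1-|u|^2)u,&-\nabla^\perp h&=j&&\text{in }\Om,\\
\nu\cdot\nabla_Au&=0,&h&=\hex&&\text{on }\p\Om.
\end{aligned}\right.
\end{equation}
We work in the Coulomb gauge. Solutions are then smooth and satisfy $|u|\le1$ and $h\in H^1(\Om)$, see \cite[Chapter 3]{SS}. The second equation gives $\mu=-\Delta h+h$.

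We call a solution \emph{stable in} an open set $V\subset\Om$ if the quadratic form
\[
(w,B)\mapsto\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\GL_\e(u+tw,A+tB)
\]
is non-negative on smooth pairs with compact support in $V$. Its \emph{Morse index} is the largest dimension of a space of smooth pairs, compactly supported in $\Om$, on which this form is negative definite. Local minimizers, and solutions that are stable in the sense of \cite{R}, have index zero.

We consider sequences of solutions $(u_\e,A_\e)$ with $\e\to0$, with fields $h_\e$ and vorticities $\mu_\e$. From now on, in limiting statements, $h$ and $\mu$ denote the rescaled limits. In the regime
\begin{equation}\label{eq:regime}
\GL_\e(u_\e,A_\e)\le C\hex^2,\qquad \hex/|\log\e|\to\lambda\in(0,\infty),
\end{equation}
these limits were described by Sandier and Serfaty.

\begin{theorem}[{\cite{SS03}, \cite[Theorem 13.1]{SS}}]\label{th:SS}
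For solutions of \eqref{eq:GL} satisfying \eqref{eq:regime}, along a subsequence, $h_\e/\hex\to h$ weakly in $H^1(\Om)$ and strongly in $W^{1,p}(\Om)$ for $1<p<2$. The limiting vorticity $\mu=-\Delta h+h$ is a measure, and the tensor $T_h=\nabla h\otimes\nabla h-\frac12(|\nabla h|^2+h^2)\Id$ is divergence-free.
\end{theorem}

Such a measure is the sum of $h\one_{\{\nabla h=0\}}$ and of a part carried by curves \cite{R19}. The second part is absent for minimizers \cite[Chapter 7]{SS}, but it occurs for solutions built by Aydi \cite{Aydi}. Open Problem 15 of \cite{SS} asks whether stability makes $\mu$ more regular.

The closest earlier work is by Rodiac \cite{R}. Let $\Phi_t$ be the flow of $\eta\in C_c^\infty(\Om,\R^2)$, and let $\delta^2\GL_\e(u,A,\eta)$ be the second derivative at $t=0$ of $\GL_\e(u\circ\Phi_t^{-1},(\Phi_t^{-1})^*A)$. Set
\begin{align*}
Q^0_h(\eta)&=\int_\Om\Big(|\D\eta^T\nabla^\perp h|^2-|\nabla h|^2\det\D\eta+h^2\big[(\dive\eta)^2-\det\D\eta\big]\Big),\\
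Q_h(\eta)&=Q_h^0(\eta)+\frac1\lambda\int_\Om\Big(\frac{|\D\eta|^2}2-\det\D\eta\Big)\dd|\mu|.
\end{align*}
Under \eqref{eq:regime} and the additional hypothesis
\begin{equation}\label{H}\tag{H}
\frac{\GL_\e(u_\e,A_\e)}{\hex^2}\longrightarrow\frac{|\mu|(\Om)}{2\lambda}+\frac12\int_\Om\big(|\nabla h|^2+|h-1|^2\big),
\end{equation}
\cite[Theorem 1.3]{R} states that either $h\equiv1$ or $\delta^2\GL_\e(u_\e,A_\e,\eta)/\hex^2\to Q_h(\eta)$, so that $Q_h\ge0$ for stable solutions. This condition can hold for a vorticity carried by a line \cite[Proposition 4.1]{R}. It was therefore suggested in \cite{R} that stability may not imply regularity.

\subsection{Main results}

We show that it does.

\begin{theorem}\label{th:main}
Let $(u_\e,A_\e)$ be solutions of \eqref{eq:GL} which are stable or, more generally, have uniformly bounded Morse index. Assume that $\hex\to\infty$ and
\begin{equation}\label{eq:energy}
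\GL_\e(u_\e,A_\e)\le C\hex\big(\hex+|\log\e|\big).
\end{equation}
Assume also that $\hex=o(\e^{-1/2})$ or, more generally, that
\begin{equation}\label{P}
\frac1{\e^2}\int_K(1-|u_\e|^2)^2=o(\hex^2)\quad\text{for every compact }K\subset\Om.
\end{equation}
Then, along a subsequence, $h_\e/\hex\to h$ in $L^2(\Om)$ and $\mu_\e/\hex\to\mu=-\Delta h+h$ in distributions. Here $h\in W^{2,q}(\Om)$ for all $q<\infty$, $h=1$ on $\p\Om$, $0\le h\le1$, and
\begin{equation}\label{eq:patch}
\mu=h\,\one_{\{\nabla h=0\}}.
\end{equation}
\end{theorem}

In particular $0\le\mu\le1$. The theorem applies in the regime \eqref{eq:regime} with no further assumption. Hence solutions in that regime whose limiting vorticity charges a curve, as in \cite{Aydi}, have a Morse index tending to infinity.

Equation \eqref{eq:patch} was obtained in \cite{SS} under the a priori assumption that $\mu\in L^p$ for some $p>1$. It is the free boundary problem of \cite{CS,CSS}, whose solutions are locally $C^{1,1}$. No better regularity can be expected, since for minimizers $\mu$ is a multiple of a characteristic function \cite[Chapter 7]{SS}.

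The right-hand side of \eqref{eq:energy} is the energy of a configuration with $O(\hex)$ vortices. Local minimizers with that many vortices are constructed in \cite{CoS,CJ}. When $\hex\ll|\log\e|$, the bound \eqref{eq:energy} does not control $h_\e/\hex$ in $H^1$, so even the finiteness of the energy of $h$ is part of the conclusion. Condition \eqref{P} is also automatic if $\e\hex\to\infty$. It remains a hypothesis only in the window $\e^{-1/2}\lesssim\hex\lesssim\e^{-1}$.

Our second result removes both \eqref{H} and the alternative $h\equiv1$ from the theorem of \cite{R}.

\begin{theorem}\label{th:inner}
In the setting of Theorem \ref{th:SS}, pass to a subsequence along which $|\nabla_{A_\e}u_\e|^2/\hex^2\rightharpoonup|\nabla h|^2+\kappa$ as measures in $\Om$. Then $\kappa\ge0$ and, for all $\eta\in C_c^\infty(\Om,\R^2)$,
\begin{equation}\label{eq:inner}
\lim_{\e\to0}\frac{\delta^2\GL_\e(u_\e,A_\e,\eta)}{\hex^2}=Q_h^0(\eta)+\int_\Om\Big(\frac{|\D\eta|^2}2-\det\D\eta\Big)\dd\kappa.
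\end{equation}
If the Morse indices are bounded, then $Q_h(\eta)\ge Q_h^0(\eta)\ge0$.
\end{theorem}

Under \eqref{H} one has $\kappa=|\mu|/\lambda$ by \cite[Proposition 3.1]{R}, and \eqref{eq:inner} is then Rodiac's formula.

We mention some other related results. For a bounded number of vortices and no magnetic field, Serfaty \cite{Ser} proved that stability passes to the renormalized energy. Liu and Zhao \cite{LZ} recently classified the stable entire solutions of the non-magnetic equation whose modulus tends to one at infinity; we do not use their result. For local minimizers of continuum interaction energies, it is known that strong repulsion rules out concentration on small sets \cite{BCLR,CDM}. Theorem \ref{th:main} is in the same spirit, but it uses only the second variation at fixed $\e$.

\subsection{The Ginzburg-Landau equations without magnetic field}

Critical points of $E_\e(u)=\frac12\int_\Om\big(|\nabla u|^2+\frac1{2\e^2}(1-|u|^2)^2\big)$ solve
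\begin{equation}\label{eq:GL0}
-\Delta u=\e^{-2}(1-|u|^2)u\quad\text{in }\Om.
\end{equation}
Stability and the Morse index are defined as above, with $A=B=0$. We impose no boundary condition, but we assume $|u|\le1$. This holds for Neumann conditions and for Dirichlet data of modulus one.

When $E_\e(u_\e)\le C|\log\e|^2$, the limiting condition given by inner variations is satisfied by every critical limiting vorticity \cite[Proposition 4.2]{R}. Stability nevertheless excludes all of them except zero.

\begin{theorem}\label{th:without}
Let $u_\e$ be solutions of \eqref{eq:GL0} with $|u_\e|\le1$ and uniformly bounded Morse index. If $E_\e(u_\e)\le Cn_\e^2$ with $1\le n_\e=o(\e^{-1/2})$, then $n_\e^{-1}\curl\langle iu_\e,\nabla u_\e\rangle\to0$ in distributions.
\end{theorem}

\subsection{Method of proof}

An inner variation moves the vortices, but it also distorts the current around each of them. This distortion costs an energy of order $|\log\e|$ per vortex. It produces the last term of \eqref{eq:inner} and hides the instability of curves. We remove it by correcting the vector potential. What remains is the second variation of the London energy under transport of $\mu_\e$, with an error that involves only the energy of the vortex cores. This inequality holds for each $\e$.

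We test it on transverse plane waves and average over their directions. This bounds the Fourier transform of the vorticity in $L^2$ on large discs, and gives $\mu\in L^2_\loc$ in the limit. Adding the second variations of a field and of its rotation by $\pi/2$, as we do along the way, is a device going back to Lawson and Simons \cite{LS}. A second family of waves shows that the stress-energy tensor converges, and \eqref{eq:patch} follows.

The core energy is estimated by the Pohozaev identity on growing discs, an idea taken from \cite[Chapter 5]{SS}. Theorem \ref{th:inner} uses the weak $(1,1)$ bound for a singular integral to identify a weak limit, much as in \cite{DPR}.

\subsection{Organization of the paper}

Section \ref{sec:var} contains the corrected inner variations, and Section \ref{sec:fourier} the Fourier estimates. In Section \ref{sec:limit} we pass to the limit and prove the theorems. Section \ref{sec:concl} lists what is left open. The Appendix states three results quoted from the literature.

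\subsection{Notations}

We write $\langle z,w\rangle=\mathrm{Re}(z\bar w)$, $F^\perp=(-F_2,F_1)$, $\p_k^A=\p_k-iA_k$ and $\p_z=\frac12(\p_1-i\p_2)$. Thus $\curl F^\perp=\dive F$. The scalar product of matrices is $M:N$, and $\nu$ is the outer normal. We identify $\R^2$ with $\mathbb C$. The Fourier transform is unitary, $\|f\|_{H^s}^2=\int(1+|\xi|^2)^s|\hat f|^2$, and $G=(1-\Delta)^{-1}$ on $\R^2$. Constants never depend on $\e$ or on the solution.

\section{Corrected inner variations}\label{sec:var}

\subsection{A common setting}

We treat both problems together by means of a parameter $a\in\{0,1\}$.
\begin{itemize}
\item If $a=1$, then $(u,A)$ solves \eqref{eq:GL} and $h=\curl A$.
\item If $a=0$, then $A=0$, and $u$ solves \eqref{eq:GL0} with $|u|\le1$. Since $\dive j=0$, we can define $h$ as the function of mean zero with $j=-\nabla^\perp h$.
\end{itemize}
In both cases $h$ is smooth in $\Om$, and
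\[
j=-\nabla^\perp h,\qquad\mu=\curl(j+A)=ah-\Delta h,\qquad|\nabla h|\le|\nabla_Au|.
\]
We put $T_h=\nabla h\otimes\nabla h-\frac12(|\nabla h|^2+ah^2)\Id$. The entries of $T_h$ are linear combinations of $ah^2$ and of the real and imaginary parts of $(\p_zh)^2$. For any $h\in H^2_\loc$,
\begin{equation}\label{eq:divT}
\dive T_h=-(ah-\Delta h)\nabla h.
\end{equation}

The matrix $S_{kl}=\langle\p_k^Au,\p_l^Au\rangle-j_kj_l$ is non-negative, because $|u|\le1$. We define the \emph{core energy density}
\[
\sigma=\tr S+\e^{-2}(1-|u|^2)^2,
\]
so that $|S|\le\sigma$.

\subsection{Transport of the vorticity}

\begin{proposition}\label{prop:key}
Let $\DD\Subset\Om$ be a disc and $\eta\in C_c^\infty(\DD,\R^2)$. Then
\begin{equation}\label{eq:first}
\Big|\int T_h:\D\eta\Big|\le C\int\sigma|\D\eta|.
\end{equation}
Suppose that the solution is stable in $\DD$. Let $F\in C_c^\infty(\DD,\R^2)$ and $f=\dive(F-\mu\eta)$, and assume that $f=0$ if $a=0$. Then
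\begin{equation}\label{eq:second}
\int\big(|F|^2+f^2+\mu\,\D^2h[\eta,\eta]\big)\ge-C\int\sigma|\D\eta|^2.
\end{equation}
The constant $C$ is universal.
\end{proposition}

\begin{proof}
Let $F$ be as in the statement; for \eqref{eq:first} take $F=\mu\eta$. For small $t$ let $\Psi_t(x)=x+t\eta(x)$, $u_t=u\circ\Psi_t^{-1}$ and $A_t=(\Psi_t^{-1})^*A$. The current of $(u_t,A_t)$ is $j_t=(\Psi_t^{-1})^*j$. Its vorticity $\mu_t=\curl(j_t+A_t)$ is the push-forward of $\mu\dd x$ by $\Psi_t$. Hence $\p_t\mu_t+\dive(\mu_t\,\eta\circ\Psi_t^{-1})=0$. Define
\[
F_t=t(F-\mu\eta)+\int_0^t\mu_s\,\eta\circ\Psi_s^{-1}\dd s,\qquad B_t=j_t-j+F_t^\perp.
\]
Then $F_t=tF+O(t^2)$ and $\dive F_t=tf-(\mu_t-\mu)$. It follows that
\begin{equation}\label{eq:newfields}
\curl(A_t+B_t)=\curl A+tf,\qquad j_t-B_t=-(\nabla h+F_t)^\perp.
\end{equation}

If $a=1$, let $\mathcal E(t)=\GL_\e(u_t,A_t+B_t)$. If $a=0$, then $\curl B_t=0$, so $B_t=\nabla\varphi_t$ with $\varphi_t\in C_c^\infty(\DD)$. In that case let $\mathcal E(t)=E_\e(e^{-i\varphi_t}u_t)$, and note that $|\nabla(e^{-i\varphi_t}u_t)|=|\nabla_{B_t}u_t|$. In both cases we have a smooth curve of configurations which agree with the solution outside a fixed compact subset of $\DD$. Therefore $\mathcal E'(0)=0$, and $\mathcal E''(0)\ge0$ if the solution is stable in $\DD$.

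Since $|u_t|\le1$,
\[
|\nabla_{A_t+B_t}u_t|^2=|\nabla_{A_t}u_t|^2-2j_t\cdot B_t+|u_t|^2|B_t|^2\le\big(|\nabla_{A_t}u_t|^2-|j_t|^2\big)+|j_t-B_t|^2,
\]
with equality at $t=0$. Set $J_t=\Id+t\D\eta$ and
\[
\Sigma(t)=\int_\DD\Big(\frac12S:J_t^{-1}J_t^{-T}+\frac{(1-|u|^2)^2}{4\e^2}\Big)\det J_t.
\]
A change of variables and \eqref{eq:newfields} give
\[
\mathcal E(t)-\mathcal E(0)\le\Sigma(t)-\Sigma(0)+\int\Big(\nabla h\cdot F_t+\frac{|F_t|^2}2\Big)+a\int\Big(t(h-\hex)f+\frac{t^2f^2}2\Big).
\]
Now $\int f=0$, $af=f$ and $\int\nabla h\cdot F_t=-t\int hf+\int\mu\,(h\circ\Psi_t-h)$. Consequently
\[
\mathcal E(t)-\mathcal E(0)\le\Sigma(t)-\Sigma(0)+t\int\mu\,\eta\cdot\nabla h+\frac{t^2}2\int\big(|F|^2+f^2+\mu\,\D^2h[\eta,\eta]\big)+O(t^3).
\]
The coefficient of $t$ on the right must vanish. In the stable case the coefficient of $t^2$ must be non-negative. The formula for $\Sigma$ shows that $|\Sigma'(0)|\le C\int\sigma|\D\eta|$ and $|\Sigma''(0)|\le C\int\sigma|\D\eta|^2$. Together with \eqref{eq:divT}, this proves both claims.
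\end{proof}

We now choose $F$ almost optimally. Let $\DD_s$ be the disc of radius $s$ around a fixed point, and assume $\DD_{3r}\Subset\Om$.

\begin{corollary}\label{cor:key}
If the solution is stable in $\DD_{3r}$, then for all $\eta\in C_c^\infty(\DD_r,\R^2)$,
\[
\int\frac{|\xi\cdot\widehat{\mu\eta}(\xi)|^2}{a+|\xi|^2}\dd\xi+\int\mu\,\D^2h[\eta,\eta]\ge-C\int\sigma|\D\eta|^2-C_r\|\mu\eta\|_{H^{-2}}^2.
\]
\end{corollary}

\begin{proof}
Let $\psi$ be the convolution of $\dive(\mu\eta)$ with the standard fundamental solution of $a-\Delta$, and let $F^0=-\nabla\psi$. Then $\dive(F^0-\mu\eta)=-a\psi$, and $\int_{\R^2}(|F^0|^2+a\psi^2)$ equals the first integral in the statement. The fundamental solution is smooth away from the origin. So on the annulus $\DD_{3r}\setminus\DD_{2r}$ we have $|\psi|+|\nabla\psi|\le C_r\|\mu\eta\|_{H^{-2}}$.

Fix $\zeta\in C_c^\infty(\DD_{3r})$ equal to $1$ near $\overline{\DD}_{2r}$. If $a=1$, take $F=\zeta F^0$. If $a=0$, then on the annulus $F^0$ is divergence-free and has zero flux through circles. Thus $F^0=\nabla^\perp\vartheta$ there, with $|\vartheta|\le C_r\|\mu\eta\|_{H^{-2}}$. We then take $F=F^0$ in $\DD_{2r}$ and $F=\nabla^\perp(\zeta\vartheta)$ in the annulus, so that $f=0$. In both cases the annulus contributes at most $C_r\|\mu\eta\|^2_{H^{-2}}$ to $\int(|F|^2+f^2)$. We conclude by \eqref{eq:second}.
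\end{proof}

\section{Analysing the stability condition}\label{sec:fourier}

Fix a real function $\chi\in C_c^\infty(\DD_r)$ and set $m=\chi\mu$. Then
\begin{equation}\label{eq:m}
Gm=\chi h+GR,\qquad R=2\dive(h\nabla\chi)-h\Delta\chi-(1-a)\chi h.
\end{equation}
In particular
\begin{equation}\label{eq:mR}
\|m\|_{H^{-2}}+\|R\|_{H^{-1}}\le C\|h\|_{L^2(\DD_{3r})}.
\end{equation}
For $L\ge1$ we define
\[
\RR(L)=\int_{\DD_{3r}}(h^2+L^2\sigma).
\]

\begin{proposition}\label{prop:fourier}
Suppose that the solution is stable in $\DD_{3r}$. For all $L\ge2$ and $b>2$,
\begin{align}
\int\min\{1,(L/|\xi|)^b\}\,|\hat m|^2\dd\xi&\le C\,\RR(L),\label{eq:A}\\
\Big|\int_{|\xi|>L}\frac{\bar\xi^{\,2}}{|\xi|^4}\,|\hat m|^2\dd\xi\Big|&\le CL^{-2}\,\RR(L),\label{eq:B}
\end{align}
where $C$ depends only on $r$, $\chi$ and $b$.
\end{proposition}

\begin{proof}
\emph{Step 1: plane waves.} For a unit vector $v$ and $k\in\R^2$ let
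\[
p_v(\xi)=\frac{(\xi\cdot v)^2}{a+|\xi|^2},\qquad q(k,v)=\int p_v(\xi+k)|\hat m(\xi)|^2\dd\xi+\int\chi^2\mu\,\D^2h[v,v].
\]
Apply Corollary \ref{cor:key} to $\chi\cos(k\cdot x)v$ and to $\chi\sin(k\cdot x)v$, and add the two inequalities. This gives
\begin{equation}\label{eq:q}
q(k,v)\ge-C(1+|k|^2)\int_{\DD_{3r}}\sigma-C\int\frac{|\hat m(\xi)|^2\dd\xi}{(1+|\xi+k|^2)^2}.
\end{equation}
By \eqref{eq:mR}, it follows that $q(0,v)\ge-C\RR(1)$.

Since $\Delta h=ah-\mu$, the terms $\int m^2$ cancel in the sum
\[
q(0,v)+q(0,v^\perp)=a\Big(\int m\chi h-\int m\,Gm\Big).
\]
This sum vanishes if $a=0$. If $a=1$, by \eqref{eq:m} it equals
\[
-\int(\chi h+GR)R=\int h^2|\nabla\chi|^2-\|R\|_{H^{-1}}^2.
\]
Using the lower bound for $q(0,v^\perp)$, we obtain $q(0,v)\le C\RR(1)$. Subtracting \eqref{eq:q}, we find for $|k|\ge1$
\begin{equation}\label{eq:star}
\int\big(p_v(\xi)-p_v(\xi+k)\big)|\hat m(\xi)|^2\dd\xi\le C\RR(|k|)+C\int\frac{|\hat m(\xi)|^2\dd\xi}{(1+|\xi+k|^2)^2}.
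\end{equation}

\emph{Step 2: proof of \eqref{eq:A}.} If $\RR(1)=0$ then $m=0$. Otherwise the number
\[
\Lambda=\sup_{L\ge1}\frac1{\RR(L)}\int_{|\xi|\le L}|\hat m|^2
\]
is finite, because $m\in L^2$. Since $\RR(2^lL)\le4^l\RR(L)$, summing over dyadic annuli gives
\begin{equation}\label{eq:dyadic}
\int\min\{1,(L/|\xi|)^b\}|\hat m|^2\le C_b\Lambda\RR(L)\qquad(L\ge1,\ b>2).
\end{equation}
So it is enough to bound $\Lambda$.

Take $v=k^\perp/|k|$ in \eqref{eq:star} and average over the circle $|k|=K:=2L$. The mean of $p_v(\xi)$ is $|\xi|^2/(2(a+|\xi|^2))$. The mean of $p_v(\xi+k)$ is
\[
\frac1{2\pi}\int_0^{2\pi}\frac{|\xi|^2\sin^2\theta}{\alpha+\beta\cos\theta}\dd\theta=\frac{|\xi|^2}{\alpha+\sqrt{\alpha^2-\beta^2}},\qquad\alpha=a+|\xi|^2+K^2,\quad\beta=2K|\xi|.
\]
Because $\alpha^2-\beta^2=(a+|\xi|^2-K^2)^2+4aK^2$, the last denominator is at least $2\max\{a+|\xi|^2,K^2\}$. The mean of $p_v(\xi)-p_v(\xi+k)$ is therefore at least
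\[
\frac12\Big(\frac{|\xi|^2}{a+|\xi|^2}-\frac{|\xi|^2}{4L^2}\Big)_+.
\]
This is non-negative everywhere, and at least $1/8$ when $1\le|\xi|\le L$.

The mean of $(1+|\xi+k|^2)^{-2}$ is at most $C/L$ for all $\xi$, and at most $C|\xi|^{-4}$ for $|\xi|\ge4L$. Hence it is at most $CL^{-1}\min\{1,(L/|\xi|)^4\}$. We use \eqref{eq:dyadic} for this term and \eqref{eq:mR} for the region $|\xi|\le1$. We arrive at
\[
\int_{|\xi|\le L}|\hat m|^2\le C_0\Big(1+\frac\Lambda L\Big)\RR(L)\qquad(L\ge1).
\]
For $L\ge2C_0$ the right side is at most $(C_0+\Lambda/2)\RR(L)$. For $L\le2C_0$ the left side is at most $C\RR(1)$, by \eqref{eq:mR}. Thus $\Lambda\le C+\Lambda/2$, and \eqref{eq:A} follows.

\emph{Step 3: proof of \eqref{eq:B}.} Now keep $v$ fixed, put $K=L/2$, and sum \eqref{eq:star} over the four vectors $k=(\pm K,0),(0,\pm K)$. Let $\phi$ be the angle from $v$ to $\xi$, so that $p_v=\cos^2\phi\,\big(1-a/(a+|\xi|^2)\big)$. For $|\xi|\ge1$ we have $|\D^4p_v|\le C|\xi|^{-4}$ and $\Delta p_v=-2|\xi|^{-2}\cos2\phi+O(|\xi|^{-4})$. By Taylor's formula, for $|\xi|>L$,
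\[
\sum_k\big(p_v(\xi)-p_v(\xi+k)\big)=\frac{2K^2\cos2\phi}{|\xi|^2}+O\Big(\frac{L^4}{|\xi|^4}\Big).
\]
For $|\xi|\le L$ this sum is bounded by $4$ in absolute value. Moreover $(1+|\xi+k|^2)^{-2}\le C\min\{1,(L/|\xi|)^4\}$. All the error terms are thus controlled by \eqref{eq:A} with $b=4$, and
\[
\int_{|\xi|>L}\frac{\cos2\phi}{|\xi|^2}|\hat m|^2\le CL^{-2}\RR(L).
\]
Finally $\cos2\phi=\mathrm{Re}(v^2\bar\xi^{\,2})/|\xi|^2$. Taking the supremum over $v$ gives \eqref{eq:B}.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

\subsection{The core energy}

The next estimate does not use stability.

\begin{proposition}\label{prop:core}
Let $\e\le1$, and let $M\ge1$ satisfy $\int_\Om\big(|\nabla_Au|^2+\e^{-2}(1-|u|^2)^2+ah^2\big)\le M$. Let $\chi\in C_c^\infty(\Om,[0,1])$. There is $C=C(\Om,\chi)$ such that
\begin{equation}\label{eq:core1}
\int\chi^4\sigma\le\frac C{\e^2}\int_{\supp\chi}(1-|u|^2)^2+C\e^2M.
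\end{equation}
If $\e M\le1/2$, then also
\begin{equation}\label{eq:core2}
\frac1{\e^2}\int\chi^2(1-|u|^2)^2\le\frac{CM}{|\log(\e M)|}.
\end{equation}
\end{proposition}

\begin{proof}
Put $y=1-|u|^2\in[0,1]$ and $\gamma=|\nabla_Au|^2$. The identity $|u|^2\gamma=|j|^2+\frac14|\nabla y|^2$ and the equation for $u$ give
\begin{equation}\label{eq:y}
\sigma=y\gamma+\frac14|\nabla y|^2+\frac{y^2}{\e^2},\qquad\gamma=-\frac12\Delta y+\frac{|u|^2y}{\e^2}.
\end{equation}

\emph{Proof of \eqref{eq:core1}.} Let $P=\e^{-2}\int_{\supp\chi}y^2$. Multiplying the second identity in \eqref{eq:y} by $\chi^4y$ and integrating, we get
\begin{equation}\label{eq:ygamma}
\int\chi^4y\gamma=\frac12\int\chi^4|\nabla y|^2+O(P).
\end{equation}
Let $\Gamma^2=\sum_{k,l}|\p_k^A\p_l^Au|^2$. Differentiate the equation for $u$, using $[\p_1^A,\p_2^A]=-iah$ and $|\nabla h|^2\le\gamma$. This gives the Bochner formula
\[
\frac12\Delta\gamma=\Gamma^2+\frac1{\e^2}\Big(\frac12|\nabla y|^2-y\gamma\Big)+O\big(a(1+|h|)\gamma\big).
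\]
Integrating against $\chi^4$ and using \eqref{eq:ygamma}, we obtain
\[
\int\chi^4\Gamma^2\le C\e^{-2}P+CM+Ca\int\chi^4|h|\gamma.
\]
Next multiply the second identity in \eqref{eq:y} by $\chi^4\gamma$. Since $|\nabla y|\le2\gamma^{1/2}$ and $|\nabla\gamma|\le2\gamma^{1/2}\Gamma$,
\[
\int\chi^4\gamma^2\le2\int\chi^4\gamma\Gamma+C\int\chi^3\gamma^{3/2}+\e^{-2}\int\chi^4y\gamma.
\]
By Young's inequality, the last two estimates imply $\int\chi^4\gamma^2\le C\e^{-2}P+CM$. The Cauchy-Schwarz inequality then gives $\int\chi^4y\gamma\le CP+C\e^2M$. With \eqref{eq:ygamma} and \eqref{eq:y}, this proves \eqref{eq:core1}.

\emph{Proof of \eqref{eq:core2}.} Put $\delta=(\e M)^{1/4}$. We may assume that $\delta$ is small, since the left side of \eqref{eq:core2} is at most $M$. We have $\int\chi y\,|\nabla(\chi y)|\le C\e M$. By the coarea formula and Sard's theorem, there is a regular value in $(\delta/2,\delta)$ of $\chi y$ whose level set has length at most $C\e M/\delta^2=C\delta^2$. This level set is a finite union of closed curves, and they enclose $\{\chi y\ge\delta\}$.

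Cover each curve by a disc whose radius is its length, and merge the discs that meet. We obtain a set $V_0\supset\{\chi y\ge\delta\}$, which is a finite union of disjoint closed discs meeting $\supp\chi$, of total radius at most $C\delta^2$. Outside $V_0$ we use $y=|u|^2y+y^2$ and \eqref{eq:y}:
\[
\int_{\Om\setminus V_0}\frac{\chi^2y^2}{\e^2}\le\delta\int\frac{\chi y}{\e^2}=\delta\int\Big(\chi\gamma+\frac12y\Delta\chi+\frac{\chi y^2}{\e^2}\Big)\le C\delta M.
\]

For the part in $V_0$ we use the stress-energy tensor
\begin{equation}\label{eq:Teps}
(T_\e)_{kl}=\langle\p_k^Au,\p_l^Au\rangle-\Big(\frac\gamma2+\frac{y^2}{4\e^2}-\frac{ah^2}2\Big)\delta_{kl},
\end{equation}
which is divergence-free. On a disc $\DD\Subset\Om$ of radius $\rho$, the identity $\int_\DD\tr T_\e=\rho\int_{\p\DD}T_\e\nu\cdot\nu$ yields
\begin{equation}\label{eq:Poho}
\int_\DD\frac{y^2}{2\e^2}\le a\int_\DD h^2+\rho\int_{\p\DD}\Big(\gamma+\frac{y^2}{\e^2}\Big).
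\end{equation}
Grow the discs as in Theorem \ref{th:growth} up to the time $t_*=|\log\delta|$, and call $V_t$ their union. The total radius stays below $C\delta$, so the discs stay in $\Om$. The Sobolev inequality gives $a\int_{V_t}h^2\le C\delta a\|h\|_{L^4}^2\le C\delta M$.

Now sum \eqref{eq:Poho} over the discs of $V_t$. Between merging times, the sum of the boundary terms is the derivative of the non-decreasing function $t\mapsto\int_{V_t}(\gamma+\e^{-2}y^2)$, which is bounded by $M$. Integrating over $(0,t_*)$ gives
\[
\int_{V_0}\frac{y^2}{2\e^2}\le C\delta M+\frac M{t_*}.
\]
This proves \eqref{eq:core2}.
\end{proof}

\subsection{The limiting vorticity}

In this subsection we consider a sequence of solutions in the setting of Section \ref{sec:var}, and normalizing factors $n_\e>0$.

\begin{proposition}\label{prop:local}
Suppose that the solutions are stable in $\DD_{3r}\Subset\Om$, that $h_\e/n_\e\rightharpoonup h$ in $L^2(\DD_{3r})$, and that $\int_{\DD_{3r}}\sigma_\e=o(n_\e^2)$. Then, in $\DD_r$, we have $h\in H^2_\loc$, $T_{h_\e}/n_\e^2\to T_h$ in distributions, and
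\begin{equation}\label{eq:limit}
ah-\Delta h=ah\,\one_{\{\nabla h=0\}}.
\end{equation}
\end{proposition}

\begin{proof}
We divide $h_\e$ and $\mu_\e$ by $n_\e$, and $\sigma_\e$ by $n_\e^2$, without changing notation. Put $\mu=ah-\Delta h$. Fix a real $\chi\in C_c^\infty(\DD_r)$ and use the notation of Section \ref{sec:fourier}. Then $\RR_\e(L)\le C+o(1)L^2$.

\emph{Step 1: compactness.} The distributions $m_\e$ have a fixed compact support and converge weakly in $H^{-2}$ to $m=\chi\mu$. Hence $\hat m_\e\to\hat m$ locally uniformly. By \eqref{eq:A}, $\int_{|\xi|\le L}|\hat m|^2\le C$ for every $L$. Thus $m\in L^2$ for every $\chi$, and $h\in H^2_\loc(\DD_r)$.

With $b=3$, \eqref{eq:A} also gives $\int_{|\xi|>L}|\xi|^{-3}|\hat m_\e|^2\le C/L$. So $m_\e\to m$ in $H^{-3/2}$. The $R_\e$ are bounded in $H^{-1}$ and have fixed support, so $R_\e\to R$ in $H^{-3/2}$. By \eqref{eq:m}, $\chi h_\e\to\chi h$ in $H^{1/2}$. Since this holds for every $\chi$, the formula for $R_\e$ now shows that $GR_\e\to GR$ in $H^{3/2}$.

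\emph{Step 2: convergence of the tensor.} Let $\mathfrak b(g,g')=\int\p_zg\,\p_zg'$. This form is continuous on $H^{1/2}\times H^{3/2}$. An integration by parts and \eqref{eq:m} give
\[
\int\chi^2(\p_zh_\e)^2=\mathfrak b(Gm_\e,Gm_\e)-2\mathfrak b(\chi h_\e,GR_\e)-\mathfrak b(GR_\e,GR_\e)+\int h_\e^2\chi\,\p_z^2\chi,
\]
and the same identity holds for $h$. The last three terms converge by Step 1. The first one is
\[
\mathfrak b(Gm_\e,Gm_\e)=\frac14\int\frac{\bar\xi^{\,2}}{(1+|\xi|^2)^2}|\hat m_\e|^2.
\]
The part of this integral over $|\xi|\le L$ converges. For $|\xi|>L$ the multiplier is $\bar\xi^{\,2}|\xi|^{-4}+O(|\xi|^{-4})$. By \eqref{eq:B} and \eqref{eq:A}, the part over $|\xi|>L$ is therefore at most $CL^{-2}+o(1)$ in modulus. Letting $\e\to0$ and then $L\to\infty$, we find
\[
\int\chi^2(\p_zh_\e)^2\to\int\chi^2(\p_zh)^2.
\]
Every real test function is a difference of two squares of test functions. Hence $T_{h_\e}\to T_h$ in distributions.

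\emph{Step 3: conclusion.} By \eqref{eq:first}, $\dive T_h=0$. So $\mu\nabla h=0$ almost everywhere, by \eqref{eq:divT}. On the other hand $\Delta h=0$ almost everywhere on $\{\nabla h=0\}$, because $\nabla h\in H^1_\loc$. This is \eqref{eq:limit}.
\end{proof}

\begin{proposition}\label{prop:index}
Suppose that the Morse indices are bounded, that $h_\e/n_\e\rightharpoonup h$ in $W^{1,p}(\Om)$ for some $p>1$, and that $\sigma_\e/n_\e^2\to0$ in $L^1_\loc(\Om)$. Then \eqref{eq:limit} holds in $\Om$ in the sense of distributions.
\end{proposition}

\begin{proof}
Let $I$ bound the indices. Choose a countable base of the topology made of discs. By a diagonal argument we may assume that, in each of these discs, the solutions are either eventually stable or eventually unstable. Let $Z$ be the set of points which lie in no disc of the first kind. Variations with disjoint supports are orthogonal for the second variation, so $Z$ has at most $I$ points. By Proposition \ref{prop:local}, in $\Om\setminus Z$ we have \eqref{eq:limit}, $T_{h_\e}/n_\e^2\to T_h$ and $\dive T_h=0$.

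The difference of the two sides of \eqref{eq:limit} lies in $W^{-1,p}$ and is supported in $Z$. Derivatives of Dirac masses are excluded by scaling. So near a point $x_0\in Z$ this difference equals $c\,\delta_{x_0}$ for some $c\in\R$. Since $h\in L^q$ for some $q>2$, the function $h+\frac c{2\pi}\log|x-x_0|$ is $C^1$ near $x_0$.

Take $\eta$ supported in a small disc around $x_0$, with $\eta(x)=x-x_0$ near $x_0$. The trace-free part of $\D\eta$ vanishes near $Z$. Moreover $\tr T_{h_\e}/n_\e^2=-ah_\e^2/n_\e^2$ converges in $L^1$, by Rellich's theorem. We can therefore pass to the limit in \eqref{eq:first} and obtain $\int T_h:\D\eta=0$. Integrating by parts outside the disc $\DD_\rho$ centred at $x_0$, we get
\[
0=a\int_{\DD_\rho}h^2+\rho\int_{\p\DD_\rho}T_h\nu\cdot\nu\ \xrightarrow[\rho\to0]{}\ \frac{c^2}{4\pi}.
\]
Hence $c=0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{th:main}]
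Proposition \ref{prop:core} applies with $M=C\hex(\hex+|\log\e|)$. After extraction, one of the following two cases holds for all $\e$.
\begin{itemize}
\item $\hex\ge|\log\e|$. Then $M\le C\hex^2$, and $h_\e/\hex$ is bounded in $H^1(\Om)$.
\item $\hex\le|\log\e|$. Then $M\le C\hex|\log\e|$. By Theorem \ref{th:jac}, $\mu_\e/\hex$ is bounded in $W^{-1,p}(\Om)$ for some $p>1$. Since $-\Delta h_\e+h_\e=\mu_\e$ and $h_\e=\hex$ on $\p\Om$, the sequence $h_\e/\hex$ is bounded in $W^{1,p}(\Om)$.
\end{itemize}
In both cases a subsequence of $h_\e/\hex$ converges to some $h$, weakly in $W^{1,p}$ for some $p>1$ and strongly in $L^2$. We have $h-1\in W_0^{1,p}(\Om)$.

If $\hex=o(\e^{-1/2})$, then $\e M\to0$. The quantity $M/|\log(\e M)|$ is $o(\hex^2)$ in the first case, and $O(\hex)=o(\hex^2)$ in the second. So \eqref{eq:core2} implies \eqref{P}. In turn, \eqref{P} and \eqref{eq:core1} imply that $\sigma_\e/\hex^2\to0$ in $L^1_\loc$, because $\e^2M=o(\hex^2)$.

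Proposition \ref{prop:index} now gives \eqref{eq:patch}, that is,
\[
-\Delta h+\one_{\{\nabla h\ne0\}}h=0\quad\text{in }\Om,\qquad h=1\quad\text{on }\p\Om.
\]
Elliptic regularity gives $h\in H^2(\Om)\subset L^\infty(\Om)$, and then $h\in W^{2,q}(\Om)$ for all $q<\infty$. The maximum principle gives $0\le h\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:without}]
Take $a=0$. The functions $h_\e/n_\e$ are bounded in $H^1(\Om)$. Proposition \ref{prop:core} with $M=Cn_\e^2$ gives $\sigma_\e/n_\e^2\to0$ in $L^1_\loc$. By Proposition \ref{prop:index}, every weak limit of $h_\e/n_\e$ is harmonic. Hence $\mu_\e/n_\e=-\Delta h_\e/n_\e\to0$ in distributions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:inner}]
Since $|\nabla_{A_\e}u_\e|\ge|\nabla h_\e|$, we have $\kappa\ge0$. By Proposition \ref{prop:core}, $\sigma_\e/\hex^2\to0$ in $L^1_\loc$. With $T_\e$ as in \eqref{eq:Teps}, set
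\[
\omega_\e=\hex^{-2}\big((T_\e)_{11}-(T_\e)_{22}-2i(T_\e)_{12}\big),\qquad\tau_\e=\hex^{-2}\tr T_\e.
\]
The equation $\dive T_\e=0$ reads $\p_{\bar z}\omega_\e=-\p_z\tau_\e$. We have $\tau_\e\to h^2$ in $L^1_\loc$. Moreover $\omega_\e=\hex^{-2}\big(-4(\p_zh_\e)^2+O(\sigma_\e)\big)$. So, by Theorem \ref{th:SS}, $\omega_\e\to-4(\p_zh)^2$ locally in measure.

We claim that this convergence also holds in distributions. As $\omega_\e$ is bounded in $L^1$, we may assume that it has a distributional limit. Let $\mathcal B=\p_z\p_{\bar z}^{-1}$ be the Beurling transform, and let $\chi\in C_c^\infty(\Om)$ equal $1$ on a disc $\DD$. By the weak $(1,1)$ inequality, $\mathcal B(\chi\tau_\e)\to\mathcal B(\chi h^2)$ in measure, and this convergence also holds in distributions. The functions $\omega_\e+\mathcal B(\chi\tau_\e)$ are holomorphic in $\DD$ and converge in distributions, hence locally uniformly. The limits of $\omega_\e$ in measure and in distributions therefore coincide, which proves the claim.

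The claim identifies the trace-free part, and the definition of $\kappa$ the trace, in the following limit of measures:
\[
\hex^{-2}\langle\p_k^{A_\e}u_\e,\p_l^{A_\e}u_\e\rangle\rightharpoonup(\nabla^\perp h)_k(\nabla^\perp h)_l+\tfrac12\kappa\,\delta_{kl}.
\]
Inserting this in Proposition \ref{prop:R} gives \eqref{eq:inner}.

Suppose now that the indices are bounded, so that Theorem \ref{th:main} applies. Pull back the $1$-form $j=-\nabla^\perp h$ and the $2$-forms $h$ and $\mu$ by $\Phi_t^{-1}$, and call the results $j_t$, $h_t$ and $\mu_t$. Then $\curl j_t+h_t=\mu_t$. Let
\[
\mathcal L(t)=\frac12\int_\Om\big(|j_t|^2+|h_t-1|^2\big).
\]
Change variables and expand in $t$, as for Proposition \ref{prop:R}. Since $\dive T_h=0$, this gives $\mathcal L'(0)=0$ and $\mathcal L''(0)=Q_h^0(\eta)$. By convexity,
\[
\mathcal L(t)-\mathcal L(0)\ge\int\big(j\cdot(j_t-j)+(h-1)(h_t-h)\big)=\int h(\mu_t-\mu)=\int\mu\,(h\circ\Phi_t-h).
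\]
The last integral is $o(t^2)$. Indeed $h\in H^2$, $\mu$ is bounded, and $\nabla h$ and $\D^2h$ vanish almost everywhere on $\{\mu\ne0\}$. Thus $Q_h^0(\eta)\ge0$. Finally $Q_h\ge Q_h^0$, because $|\D\eta|^2\ge2\det\D\eta$.
\end{proof}

\section{Conclusion and perspectives}\label{sec:concl}

Under \eqref{eq:energy} and for $1\ll\hex\ll\e^{-1/2}$, limiting vorticities of stable solutions have the same form \eqref{eq:patch} as those of minimizers. Proposition \ref{prop:local} uses no boundary condition. It therefore also excludes the example $h=e^{-|x_1|}$ of \cite[Proposition 4.1]{R}, although that example satisfies $Q_h\ge0$ in small squares.

Two questions remain open. First, we have not removed \eqref{P} in the window $\e^{-1/2}\lesssim\hex\lesssim\e^{-1}$. There, a wall of width $\e$ and unit length in which $|u|$ is small has energy $\e^{-1}\lesssim\hex^2$, so the energy bound does not forbid it. One would have to show that such walls are unstable. Second, we have bypassed \eqref{H}, and we have not proved that stable solutions satisfy it. Both questions appear to require an extension of the classification in \cite{LZ} to entire solutions of infinite potential energy.

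\section*{Appendix}
\setcounter{section}{1}\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\renewcommand{\theHtheorem}{A.\arabic{theorem}}

The following known results were used in Section \ref{sec:limit}.

\begin{theorem}[{\cite[Theorem 4.2]{SS}}]\label{th:growth}
Any finite family of disjoint closed discs is the initial value of a family $\mathcal D(t)$, $t\ge0$, of finite collections of disjoint closed discs with the following properties. The union of the discs is non-decreasing in $t$. The sum of their radii is $e^t$ times its initial value. Outside a finite set of merging times, each disc keeps its centre and its radius satisfies $\rho'=\rho$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.7 and 13.1]{SS}}]\label{th:jac}
Let $(u_\e,A_\e)$ solve \eqref{eq:GL}, and suppose that $M_\e:=\GL_\e(u_\e,A_\e)+\hex^2\le C\e^{-\alpha}$ with $\alpha<1/3$. There are $p\in(1,2)$ and atomic measures $\tilde\mu_\e$, of total variation at most $CM_\e/|\log\e|$, such that $\|\mu_\e-\tilde\mu_\e\|_{W^{-1,p}(\Om)}\to0$.
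\end{theorem}

\begin{proposition}[{\cite[Proposition 2.2]{R}}]\label{prop:R}
If $(u,A)$ solves \eqref{eq:GL} and $\eta\in C_c^\infty(\Om,\R^2)$, then
\begin{multline*}
\delta^2\GL_\e(u,A,\eta)=\int_\Om\Big(\sum_{k,l}\langle\p_k^Au,\p_l^Au\rangle\nabla\eta_k\cdot\nabla\eta_l+h^2(\dive\eta)^2\Big)\\
+\int_\Om\Big(\frac{(1-|u|^2)^2}{2\e^2}-|\nabla_Au|^2-h^2\Big)\det\D\eta.
\end{multline*}
\end{proposition}

\end{document}
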